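\documentclass[12pt]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,bm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmq}[thm]{Remark}

\newcommand{\tH}{\widetilde H}
\newcommand{\sa}{\mathsf a}
\newcommand{\sfb}{\mathsf b}
\newcommand{\se}{\mathsf e}
\newcommand{\KK}{\mathbb K}
\newcommand{\NN}{\mathbb N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\oM}{\overline M}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\wt}{wt}
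\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\Exp}{Exp}

\title[A positive graph formula for Macdonald polynomials]
{A positive graph formula for Macdonald polynomials and $(q,t)$-versions of
Lassalle's conjectures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We express the modified Macdonald polynomials through weighted embeddings of
connected bipartite graphs in the Young diagram. The coefficient of a graph
does not depend on the embedding. It is a polynomial in two parameters with
non-negative integer coefficients, given by a subtraction-free recursion. We
deduce Macdonald versions of both positivity conjectures of Lassalle, in
Stanley's coordinates and in free cumulants. The Jack limit is a formula
without layers, which implies the positivity and integrality theorem of
Ben Dali and Dołęga.
\end{abstract}

\maketitle

\section{Introduction}

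\subsection{Jack characters and embeddings of graphs}

The power-sum coefficients of the Jack polynomial $J^{(\alpha)}_\lambda$ deform
the irreducible characters of the symmetric group. Lassalle \cite{Las08,Las09}
studied them as functions of $\lambda$. These functions are the \emph{Jack
characters} $\theta^{(\alpha)}_\mu$, with generating series
\begin{equation}\label{eq:Falpha}
F^{(\alpha)}_\lambda:=J^{(\alpha)}_\lambda\Big|_{p_k\mapsto\delta_{k,1}+(-1)^kp_k}
=\sum_\mu(-1)^{|\mu|}\theta^{(\alpha)}_\mu(\lambda)\,p_\mu .
\end{equation}

All graphs in this paper are finite, simple and bipartite, with vertex set
$V=V_\bullet\sqcup V_\circ$ divided into black and white vertices. An
\emph{embedding} of $G$ in $\lambda$ sends black vertices to rows and white
vertices to columns, not necessarily injectively, so that the images of two
adjacent vertices meet in a box of $\lambda$. Let $N_G(\lambda)$ be the number
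of embeddings. For $\alpha=1$ \cite{Fer10,FS11a} and $\alpha=2$ \cite{FS11b},
the characters are explicit combinations of the functions $N_G$. Such formulas
account for two kinds of positivity: in Stanley's multirectangular coordinates,
and in free cumulants \cite{DFS10}. Lassalle conjectured that both persist for
general $\alpha$. Ben Dali and Dołęga wrote $\theta^{(\alpha)}_\mu$ as a sum
over layered maps and settled the first conjecture. Put $b=\alpha-1$.

\begin{thm}[\cite{BD23}]\label{thm:BD}
For $\lambda=[s_1^{r_1}\cdots s_k^{r_k}]$, the quantity
$(-1)^{|\mu|}z_\mu\theta^{(\alpha)}_\mu(\lambda)$ is a polynomial in
$b,r_1,\dots,r_k,-s_1,\dots,-s_k$ with non-negative integer coefficients.
\end{thm}

In their formula the power of $b$ attached to a map depends on its layers, that
is, on the embedding. The sum is therefore not presented as a combination of
the $N_G$. Its weights also have denominators, and integrality needs a separate
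argument. We give a formula with neither feature, and we prove it for Macdonald
polynomials.

\subsection{Macdonald characters}

Let $\tH_\lambda$ be the modified Macdonald polynomial. We use plethystic
brackets, and we set
\[
M=(1-q)(1-t),\qquad \oM=\frac{M}{qt},\qquad
\sa=-\oM,\qquad \sfb=\frac1{qt}-1 .
\]
The parameters $\sa,\sfb$ freely generate the ring of symmetric polynomials in
$q^{-1},t^{-1}$. They will play the roles of $\alpha$ and $b$. In analogy with
\eqref{eq:Falpha}, let
\[
F_\lambda:=\tH_\lambda\Big|_{p_k\mapsto 1+(-qt)^kp_k}.
\]

\begin{defi}
The \emph{characters} $\Ch_\mu$ and the \emph{connected characters} $C_{n,\nu}$
are the functions of $\lambda$ defined by
\begin{align*}
\tH_\lambda[1-MX]&=\sum_\mu(-1)^{|\mu|}\Ch_\mu(\lambda)\,m_\mu[X],\\
1-\frac{F_\lambda[X]}{F_\lambda[X-\oM y]}
&=\sum_{n\ge1}\sum_\nu C_{n,\nu}(\lambda)\,y^nh_\nu[X].
\end{align*}
\end{defi}

The values $\Ch_\mu(\lambda)$ with $|\mu|=|\lambda|$ determine $\tH_\lambda$.
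At $qt=1$ they are, up to normalization, the irreducible characters of the
Hecke algebra, by Ram's Frobenius formula \cite{Ram91}. For $t=e^\epsilon$,
$q=e^{-\alpha\epsilon}$ and $\epsilon\to0$ we have (see
Section~\ref{ssec:jack})
\begin{equation}\label{eq:Chlimit}
\epsilon^{-|\mu|-\ell(\mu)}\Ch_\mu\longrightarrow
(-1)^{|\mu|}\alpha^{\ell(\mu)}z_\mu\theta^{(\alpha)}_\mu ,
\end{equation}
while the rescaled $C_{n,\nu}$ tend to the coefficients of the logarithmic
derivatives of $F^{(\alpha)}_\lambda$.

Plethystic formulas for $\tH_\lambda[X+1]$ go back to Garsia, Haiman and Tesler
\cite{GHT99}. Ben Dali and D'Adderio \cite{BDA24} defined a different
deformation of Jack characters, from $\nabla\tH_\lambda[X+1]$. It is built one
row at a time, as in \cite{BD23}. They conjectured positivity properties for
it, and Jing and Liu \cite{JL26} have obtained results in this direction. The
functions considered here involve no $\nabla$, and our results do not address
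the conjectures of \cite{BDA24}.

\subsection{First main result: a formula in terms of connected graphs}

Give row $i$ the weight $\rho_i=t^i-t^{i-1}$ and column $j$ the weight
$\sigma_j=q^j-q^{j-1}$. Define
\[
N^{q,t}_G(\lambda)=\sum_{f}\ \prod_{v\in V_\bullet}\rho_{f(v)}
\prod_{w\in V_\circ}\sigma_{f(w)},
\]
where $f$ runs over the embeddings of $G$ in $\lambda$. In
Section~\ref{sec:model} we define polynomials $c^G_{n,\nu}\in\NN[\sa,\sfb]$,
indexed by connected graphs with at least one edge, through a subtraction-free
recursion. For fixed $n,\nu$, only finitely many are non-zero.

\begin{thm}[First main result]\label{thm:main}
For all $n\geq1$ and all partitions $\nu,\lambda$,
\[
C_{n,\nu}(\lambda)=\sum_{G\text{ connected}}c^G_{n,\nu}(\sa,\sfb)\,N^{q,t}_G(\lambda).
\]
Moreover, every monomial $\sa^g\sfb^d$ of $c^G_{n,\nu}$ satisfies
\begin{equation}\label{eq:euler}
2g+d\ \ge\ n+|\nu|-\ell(\nu)+1-|V(G)|.
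\end{equation}
\end{thm}

The right-hand side of \eqref{eq:euler} is the Euler genus of a map with
$|V(G)|$ vertices and face-type $\nu\cup(n)$. As an example, let $K_{k,l}$ be
the complete graph with $k$ black and $l$ white vertices and $P_4$ the path
with four vertices. Writing $G$ for $N^{q,t}_G$, we have
$C_{1,\emptyset}=K_{1,1}$ and
\begin{equation}\label{eq:example}
C_{2,\emptyset}=K_{1,2}+K_{2,1}+P_4+(\sa+\sfb)(K_{1,1}+K_{1,2}+K_{2,1}+P_4).
\end{equation}

\subsection{Second main result: Stanley's coordinates}

For $\lambda=[s_1^{r_1}\cdots s_k^{r_k}]$ with $s_1\ge\dots\ge s_k$, put
\[
\mathsf r_i=t^{r_1+\dots+r_i}-t^{r_1+\dots+r_{i-1}},\qquad \mathsf s_i=q^{s_i}-1 .
\]

\begin{thm}\label{thm:stanley}
Each $\Ch_\mu$ is a combination of the functions $N^{q,t}_G$ with coefficients
in $\NN[\sa,\sfb]$, given by \eqref{eq:product} below. In particular $\Ch_\mu$
and $C_{n,\nu}$ are polynomials in
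$\sa,\sfb,\mathsf r_1,\dots,\mathsf r_k,\mathsf s_1,\dots,\mathsf s_k$ with
non-negative integer coefficients.
\end{thm}

\subsection{Third main result: free cumulants}

With $\ell=\ell(\lambda)$, let
\begin{equation}\label{eq:Omega}
\Omega_\lambda(u)=(u-t^\ell)\prod_{i=1}^{\ell}
\frac{u-q^{\lambda_i}t^{i-1}}{u-q^{\lambda_i}t^{i}} .
\end{equation}
Its reciprocal is the Cauchy transform of the $(q,t)$-analogue of Kerov's
transition measure. There is a unique Laurent series $u(y)=y^{-1}+O(1)$ with
$\Omega_\lambda(u(y))=y^{-1}$. We define $R_2,R_3,\dots$ by
\[
u(y)=(1+y^{-1})\Big(1+\sum_{n\ge1}R_{n+1}(\lambda)\,y^n\Big).
\]
The ordinary free cumulants of the measure are thus
$1+R_2$, $R_2+R_3$, $R_3+R_4,\dots$

Let $G$ have no isolated vertex, and write $\partial T$ for the set of
neighbors of $T\subseteq V_\bullet$. Following \cite{DFS10,Fer15}, we call
$m\colon V_\bullet\to\{1,2,\dots\}$ \emph{expanding} if
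$|\partial T|\ge\sum_{v\in T}m(v)$ for all $T$, with equality exactly when $T$
is the set of black vertices of a union of connected components. Let
$\ex_\pi(G)$ be the number of expanding functions whose values form the
partition $\pi$.

\begin{thm}\label{thm:kerov}
The function $-C_{n,\nu}$ is a polynomial in $\sa,\sfb,R_2,R_3,\dots$ with
non-negative integer coefficients. More precisely,
\[
-C_{n,\nu}=\sum_{\pi\neq\emptyset}\Big(\sum_G c^G_{n,\nu}\ex_\pi(G)\Big)
R_{\pi_1+1}\cdots R_{\pi_{\ell(\pi)}+1}.
\]
\end{thm}

For instance $-C_{2,\emptyset}=R_3+(\sa+\sfb)(R_2+R_3)$. It is here that the
connectedness of the graphs in Theorem~\ref{thm:main} is needed.

\subsection{The Jack limit}

Let $d^G_{n,\nu}$ be the part of $c^G_{n,\nu}$ for which \eqref{eq:euler} is an
equality.

\begin{cor}\label{cor:jack}
For all $n\ge1$ and all $\lambda$,
\[
\alpha n\frac{\partial}{\partial p_n}\log F^{(\alpha)}_\lambda
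=\sum_\nu p_\nu\sum_{G\text{ connected}}d^G_{n,\nu}(\alpha,b)\,
(-\alpha)^{|V_\circ(G)|}N_G(\lambda).
\]
This identity implies Theorem~\ref{thm:BD}.
\end{cor}

The Main Conjecture of Dołęga, Féray and Śniady \cite{DFS14} asks for an
expansion of this kind in which every graph underlies a map of the prescribed
face-type. We do not prove that conjecture, as our graphs can have too many
edges. For example, $K_{2,3}$ occurs for $n=5$ and $\nu=\emptyset$.

\subsection{Outline of the paper}

Section~\ref{sec:prelim} lists the facts we use about Macdonald polynomials and
introduces the basic operators. Section~\ref{sec:model} defines the
coefficients $c^G_{n,\nu}$. In Section~\ref{sec:lax} we derive a fixed-point
equation for $F_\lambda[X-\oM y]/F_\lambda[X]$ from a Lax operator.
Section~\ref{sec:proof} transforms this equation into the recursion of
Section~\ref{sec:model} and proves Theorem~\ref{thm:main}. The other results
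are deduced in Section~\ref{sec:conseq}.

\section{Notation and preliminaries}\label{sec:prelim}

\subsection{Partitions and Macdonald polynomials}

We follow \cite{Mac95} for partitions and symmetric functions. Let
$\KK=\mathbb Q(q,t)$ and $\kappa=qt$. Let $\Lambda$ be the ring of symmetric
functions in $X$ over $\KK$, and $\Exp[A]=\sum_{k\ge0}h_k[A]$. A box
$\square=(i,j)$ in row $i$ and column $j$ has $\chi_\square=q^{j-1}t^{i-1}$,
and $B_\lambda=\sum_{\square\in\lambda}\chi_\square$. After cancellation,
\eqref{eq:Omega} becomes
\begin{equation}\label{eq:corners}
\Omega_\lambda(u)=\prod_{\square\text{ addable}}(u-\chi_\square)\Big/
\prod_{\square\text{ removable}}(u-\kappa\chi_\square).
\end{equation}
We define a power series $\beta_\lambda$ without constant term by
\begin{equation}\label{eq:beta}
\Omega_\lambda(u)=u-1+u\,\beta_\lambda(1/u).
\end{equation}

Put $E(z)=\Exp[-X/z]$, $\cT_zf=f[X+Mz]$ and $D_0f=[z^0]E(z)\cT_zf$. We use the
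following standard facts, see \cite{GHT99} and \cite[Chapter VI]{Mac95}.
\begin{itemize}
\item[(M1)] The $\tH_\lambda$ form a homogeneous basis of $\Lambda$. Their
power-sum coefficients lie in $\mathbb Q[q,t]$, and $\tH_\lambda[1]=1$.
\item[(M2)] $D_0\tH_\lambda=(1-MB_\lambda)\tH_\lambda$.
\item[(M3)] $h_1\tH_\lambda$ is a combination of the $\tH_{\lambda+\square}$,
for $\square$ addable, in which every coefficient is non-zero.
\item[(M4)] For $\alpha>0$, $t=e^\epsilon$, $q=e^{-\alpha\epsilon}$ and
$\epsilon\to0$, one has
$\tH_\lambda|_{p_k\mapsto k\epsilon^{1-k}p_k}\to J^{(\alpha)}_\lambda$.
\end{itemize}
The last one combines
$\tH_\lambda=t^{n(\lambda)}J_\lambda[X/(1-t^{-1});q,t^{-1}]$ with the usual
limit from Macdonald to Jack polynomials.

\subsection{Catalytic operators}\label{ssec:ops}

As in \cite{CD22,BD23}, we work with one extra variable $y$. We grade
$\Lambda[y]$ by $\deg y=1$ and $\deg h_k=k$, and we let $\cP$ be its
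completion. Let $\Psi$ be the algebra automorphism and $\Pi$ the
$\Lambda$-linear map given by
\[
\Psi\colon\ y\mapsto y/\kappa,\quad X\mapsto X-\oM y,
\qquad\qquad \Pi(y^n)=\sum_{k=0}^nh_ky^{n-k}.
\]
Both preserve the degree. We set
\[
\cV=\Psi\Pi,\qquad \{f,g\}=\cV(fg)-g\,\cV(f).
\]
Note that $\cV1=1$, and that $\cV(fg)=\Psi(f)\cV(g)$ if $f$ does not depend
on $y$.

We call an element of $\cP$ \emph{positive} if its coefficients on the
monomials $y^nh_\nu$ lie in $\NN[\sa,\sfb]$. We also use the additive
\emph{weight} defined by
\[
\wt\sa=2,\qquad\wt\sfb=1,\qquad\wt y=-1,\qquad\wt h_k=1-k\quad(k\ge1).
\]

\begin{lem}\label{lem:bracket}
Let $f=y^nh_\nu$ and $g=y^mh_\pi$. Then $\{f,g\}$ is positive, and each of its
monomials has weight at least $\wt f+\wt g+1$.
\end{lem}

\begin{proof}
We have
\begin{equation}\label{eq:Exp}
\Exp[-\oM x]=\frac{(1-x)(1-x/\kappa)}{(1-x/q)(1-x/t)}
=\Big(1-\frac{\sa x}{(1-x)(1-(1+\sfb)x)}\Big)^{-1},
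\end{equation}
so $h_j[-\oM]\in\sa\,\NN[\sa,\sfb]$ for $j\ge1$. Hence $\Psi y-y=\sfb y$ and
$\Psi h_k-h_k=\sum_{j\ge1}h_j[-\oM]y^jh_{k-j}$ are positive, and their
monomials have larger weight than $y$ and $h_k$ respectively. By
multiplicativity, $\Psi g-g$ is positive with weights larger than $\wt g$. The
corresponding statement for $\Pi f-f$ is clear. Moreover
\[
\Pi(fg)-g\,\Pi f=h_\nu h_\pi\sum_{k=1}^mh_{n+k}y^{m-k}
\]
is positive of weight $\wt f+\wt g+1$. It remains to write
\[
\{f,g\}=\Psi\big(\Pi(fg)-g\,\Pi f\big)+(\Psi g-g)\,\Psi\Pi f.\qedhere
\]
\end{proof}

\section{The combinatorial model}\label{sec:model}

\subsection{Three operations on graphs}

A \emph{rooted graph} is a connected graph with a distinguished black vertex.
A \emph{marked graph} is a rooted graph with a distinguished neighbor of the
root. Let $\bullet$ be the rooted graph with one vertex and $\se$ the marked
graph with one edge. We use the following operations.
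\begin{itemize}
\item For $G$ marked, $\overline G$ is the rooted graph obtained by forgetting
the mark.
\item The product $G'G$ of a rooted graph $G'$ and a rooted or marked graph $G$
is obtained by identifying the two roots.
\item For $G'$ rooted and $G$ marked, $\tw(G',G)$ is obtained from $G'G$ by
adding a black vertex adjacent exactly to the neighbors that the root has
\emph{in $G$}. This twin vertex becomes the root, and the mark is unchanged.
\end{itemize}

Consider formal sums of graphs with coefficients in $\cP$, involving finitely
many graphs in each degree. We extend the three operations by (bi)linearity and
put $\{fG',gG\}=\{f,g\}\,G'G$. Let $\bm\omega,\bm\tau,\bm\eta$ (marked) and
$\bm\Gamma,\mathbf A$ (rooted) be defined by
\begin{equation}\label{eq:system}
\begin{gathered}
\bm\omega=y\big(\se+\bm\tau+\{\mathbf A,\bm\eta\}\big),\qquad
\bm\tau=\tw(\bullet,\bm\omega)+\tw(\bm\Gamma,\bm\eta),\qquad
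\bm\eta=\bm\omega+\bm\tau,\\
\bm\Gamma=\overline{\bm\omega}\sum_{m\ge0}\overline{\bm\eta}^{\,m},\qquad
\mathbf A=(\bullet+\overline{\se})\sum_{m\ge0}\overline{\bm\eta}^{\,m},
\end{gathered}
\end{equation}
where only $\mathbf A$ has a term of degree $0$. Read in this order, the
equations determine the parts of degree $n$ from those of smaller degree. The
solution thus exists and is unique.

\begin{defi}
We let $c^G_{n,\nu}$ be the coefficient of $y^nh_\nu\,G$ in $\bm\Gamma$, after
the roots have been forgotten.
\end{defi}

\begin{prop}\label{prop:positive}
The coefficients $c^G_{n,\nu}$ lie in $\NN[\sa,\sfb]$ and satisfy
\eqref{eq:euler}.
\end{prop}

\begin{proof}
Positivity follows from Lemma~\ref{lem:bracket} by induction on the degree.
Give a graph $G$ the weight $|V(G)|-1$. Weights add under products, $\tw$
increases the total weight by $1$, and the bracket increases it by at least
$1$. By induction, all terms of $\bm\tau$ have weight at least $1$, and all
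terms of the other four series have weight at least $0$. For $\bm\Gamma$ this
is \eqref{eq:euler}.
\end{proof}

\subsection{Evaluation on a Young diagram}

Fix $\lambda$ and write $i\vee k=\max(i,k)$. For any family $(x_{ij})$ indexed
by the boxes of $\lambda$ we put
\[
x_i=\sum_{j\le\lambda_i}\sigma_jx_{ij}.
\]
Note that $\sum_{j\le\lambda_i}\sigma_j=q^{\lambda_i}-1$. A column meets rows
$i$ and $k$ if and only if it meets row $i\vee k$. In particular,
\begin{equation}\label{eq:swap}
\sum_{j\le\lambda_i}\sigma_j\sum_{k\le\lambda'_j}\rho_k\,x_{i\vee k,j}
=\sum_{k\le\ell(\lambda)}\rho_k\,x_{i\vee k}.
\end{equation}

\begin{lem}\label{lem:eval}
Let $\omega_{ij},\tau_{ij},\eta_{ij},\Gamma_i,A_i\in\cP$, the first four
without constant term, satisfy $\eta_{ij}=\omega_{ij}+\tau_{ij}$ and
\begin{align}
\omega_{ij}&=y\big(1+\tau_{ij}+\{A_i,\eta_{ij}\}\big),\label{eq:s1}\\
\tau_{ij}&=\sum_{k\le\lambda'_j}\rho_k
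\big(\omega_{i\vee k,j}+\Gamma_k\,\eta_{i\vee k,j}\big),\label{eq:s2}\\
\Gamma_i&=\frac{\omega_i}{1-\eta_i},\qquad
A_i=\frac{q^{\lambda_i}}{1-\eta_i}.\label{eq:s3}
\end{align}
Then $\sum_i\rho_i\Gamma_i=\sum_{n,\nu,G}c^G_{n,\nu}\,y^nh_\nu\,N^{q,t}_G(\lambda)$.
\end{lem}

\begin{proof}
For $G$ rooted, let $G(i)$ be the weighted sum of the embeddings sending the
root to row $i$, with the weight of the root omitted. For $G$ marked, define
$G(i,j)$ in the same way, with the mark sent to column $j$ and its weight also
omitted. Then $\bullet(i)=\se(i,j)=1$ and
$\overline G(i)=\sum_j\sigma_jG(i,j)$. Products of graphs evaluate to products.
Summing over the row $k$ of the old root gives
\[
\tw(G',G)(i,j)=\sum_{k\le\lambda'_j}\rho_k\,G'(k)\,G(i\vee k,j),
\]
since the neighbors of the twin must go to columns meeting both rows $i$ and
$k$. So the evaluation of \eqref{eq:system} solves the system of the lemma.
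That solution is unique by induction on the degree. Finally
$N^{q,t}_G(\lambda)=\sum_i\rho_iG(i)$.
\end{proof}

\section{A catalytic equation for Macdonald polynomials}\label{sec:lax}

The goal of this section is the following equation.

\begin{thm}\label{thm:fixed}
The series $Q=\Psi F_\lambda/F_\lambda=F_\lambda[X-\oM y]/F_\lambda[X]$
satisfies
\[
Q=1+\beta_\lambda\Big(\frac{yQ}{1+y}\,\cV\Big)\cdot1 .
\]
\end{thm}

The argument of $\beta_\lambda$ is the operator $\cV$ followed by a
multiplication. It raises the degree, so the right-hand side is well defined.

The proof uses the spectrum of $\cL=\cV^{-1}$. This is a form of the Lax
operator of Nazarov and Sklyanin \cite{NS15}. Spectral decompositions like
Lemma~\ref{lem:spectrum} are known, see \cite{CGM20}, and \cite{MM23} in the
Jack case. We prove what we need in our normalization.

\subsection{Two commuting operators}

Write an element of $\Lambda[y]$ as $f(y)$, and let $\cT_z$ act on its
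coefficients. Rational functions below are expanded in powers of $y/z$, $y/w$
and $z/w$. The map $\Pi^{-1}$ multiplies by $E(y)$ and keeps the non-negative
powers of $y$. Therefore
\[
\cL f(y)=[z^0]\,\frac z{z-y}\,E(z)\,\cT_zf(\kappa z).
\]
We also define the degree-preserving operator
\[
\cD f(y)=[z^0]\,E(z)\,\cT_z\Big(f(y)-\frac{Myz}{z-y}\cdot
\frac{f(y)-f(\kappa z)}{y-\kappa z}\Big).
\]

\begin{lem}\label{lem:commute}
The operator $\cD$ agrees with $D_0$ on $\Lambda$. Moreover
$\cD(yf)=y(\cD-M\cL)f$ and $\cD\cL=\cL\cD$.
\end{lem}

\begin{proof}
The first claim is clear. The divided difference of $yf$ is $y$ times that of
$f$, plus $f(\kappa z)$, which gives the second. For the third, note that
$\cT_zE(w)=\zeta E(w)$, where
\begin{equation}\label{eq:zeta}
\zeta=\frac{(w-z)(w-\kappa z)}{(w-qz)(w-tz)}
\quad\text{satisfies}\quad
1-\zeta=\frac{\zeta Mzw}{(w-z)(w-\kappa z)} .
\end{equation}
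Use $z$ for the outer operator and $w$ for the inner one. Then
$\cD\cL f=[z^0w^0]\,K_1E(z)E(w)\cT_z\cT_wf(\kappa w)$ with
\[
K_1=\frac{\zeta w}{w-y}\Big(1-\frac{Myz}{(z-y)(w-\kappa z)}\Big).
\]
In the other order, \eqref{eq:zeta} gives
\[
\cL\cD f=[z^0w^0]\,\frac z{z-y}\,E(z)E(w)\,\cT_z\cT_w
\big(f(\kappa z)+(\zeta-1)f(\kappa w)\big).
\]
The term with $f(\kappa z)$ involves no expansion in $z/w$, so we may exchange
$z$ and $w$ in it. Thus $\cL\cD f$ has the same form as $\cD\cL f$, with kernel
$K_2=\frac w{w-y}+\frac{z(\zeta-1)}{z-y}$. By \eqref{eq:zeta},
\[
K_1-K_2=\frac{y(w-z)}{(w-y)(z-y)}
\Big(1-\zeta-\frac{\zeta Mzw}{(w-z)(w-\kappa z)}\Big)=0.\qedhere
\]
\end{proof}

Let $Z_\lambda$ be the eigenspace of $\cD$ in degree $|\lambda|$ for the
eigenvalue $1-MB_\lambda$. It is stable under $\cL$ and $\cV$.

\begin{lem}\label{lem:spectrum}
We have $\Lambda[y]=\bigoplus_\lambda Z_\lambda$. The space $Z_\lambda$ has a
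basis $\psi_{\lambda,\square}$, indexed by the addable boxes, with
$\cL\psi_{\lambda,\square}=\chi_\square\psi_{\lambda,\square}$. A second basis
consists of $\tH_\lambda$ and the vectors $y\psi_{\lambda-\square,\square}$ for
$\square$ removable.
\end{lem}

\begin{proof}
We use induction on the degree $n$. Since
$\Lambda[y]=\Lambda\oplus y\Lambda[y]$, the $\tH_\lambda$ with $|\lambda|=n$
and the $y\psi_{\mu,\square}$ with $|\mu|=n-1$ form a basis in degree $n$. By
(M2) and Lemma~\ref{lem:commute} they lie in $Z_\lambda$ and $Z_{\mu+\square}$
respectively. The $B_\lambda$ are distinct, so we obtain the direct sum and the
second basis. In particular $\dim Z_\lambda$ is the number of addable boxes.

Let $\vartheta f=\cV(yf)|_{y=0}$, so that $\vartheta f=h_1f$ for $f\in\Lambda$.
Since $\cD$ commutes with $\cV$ and preserves both $\Lambda$ and
$y\Lambda[y]$, we have $D_0\vartheta=\vartheta(\cD-M\cL)$. Hence
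$\vartheta(Z_\lambda)$ is $D_0$-stable and contains $h_1\tH_\lambda$. By (M2)
and (M3), $1-MB_\lambda-M\chi_\square$ is an eigenvalue of $D_0$ on
$\vartheta(Z_\lambda)$ for every addable box. So each such $\chi_\square$ is an
eigenvalue of $\cL$ on $Z_\lambda$. This gives $\dim Z_\lambda$ distinct
eigenvalues.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:fixed}}

Number the removable boxes of $\lambda$ by $k$, and abbreviate
$\chi_k=\chi_{\square_k}$ and $\psi_k=\psi_{\lambda-\square_k,\square_k}$. For
every $f$ we have $\cL(yf)-\kappa y\cL f\in\Lambda$. Also
$\Psi\tH_\lambda=\cV\tH_\lambda$ lies in $Z_\lambda$ and reduces to
$\tH_\lambda$ at $y=0$. By Lemma~\ref{lem:spectrum} there are scalars
$\gamma_k,\delta_k$ with
\begin{equation}\label{eq:arrow}
\cL(y\psi_k)=\kappa\chi_k\,y\psi_k+\gamma_k\tH_\lambda,\qquad
\Psi\tH_\lambda=\tH_\lambda+\sum_k\delta_k\,y\psi_k .
\end{equation}
Applying $\cL$ to the second identity gives
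\[
\cL\tH_\lambda=\Big(1-\sum_k\gamma_k\delta_k\Big)\tH_\lambda
-\sum_k\kappa\chi_k\delta_k\,y\psi_k .
\]
We now compute $\det(u-\cL)/\prod_k(u-\kappa\chi_k)$ on $Z_\lambda$ in the two
bases. By \eqref{eq:corners},
\[
\Omega_\lambda(u)=u-1+\sum_k\gamma_k\delta_k
+\sum_k\frac{\kappa\chi_k\gamma_k\delta_k}{u-\kappa\chi_k},
\quad\text{that is,}\quad
\beta_\lambda(x)=\sum_k\frac{\gamma_k\delta_k\,x}{1-\kappa\chi_kx}.
\]

Let $\cS$ be the substitution $p_k\mapsto p_k+(-1/\kappa)^k$, which fixes $y$
and commutes with $\Psi$. By homogeneity, $F:=\cS\tH_\lambda$ is a non-zero
scalar multiple of $F_\lambda$. Let $Y_-f=(f(y)-f(0))/y$. Then
$\Pi=\sum_jh_jY_-^j$, so $\Pi\cS=\cS\Pi(1+Y_-/\kappa)$, and hence
$\cV\cS=\cS\cV(1+Y_-/\kappa)$. The first identity in \eqref{eq:arrow} shows
that $(1+Y_-/\kappa)\cL(y\psi_k)=\cL(y\psi_k+\psi_k)$. Therefore
\[
\cV\cS\cL(y\psi_k)=(1+y)\,\cS\psi_k .
\]
With $\phi_k=y\,\cS\psi_k$ and $\cZ=\frac y{1+y}\cV$, this reads
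$\cZ(\kappa\chi_k\phi_k+\gamma_kF)=\phi_k$. Thus
$\phi_k=\gamma_k\cZ(1-\kappa\chi_k\cZ)^{-1}F$ in $\cP$. Applying $\cS$ to the
second identity in \eqref{eq:arrow}, we get
\[
\Psi F=F+\sum_k\delta_k\phi_k=F+\beta_\lambda(\cZ)F .
\]
By (M1), $F$ is invertible in $\cP$. As operators,
$F^{-1}\cZ F=\frac{yQ}{1+y}\cV$. Dividing by $F$ completes the proof.\qed

\section{Proof of the first main result}\label{sec:proof}

\subsection{Distributing $\beta_\lambda$ over the boxes}

Define power series $E_{ij}(x)$, for $(i,j)\in\lambda$, by
\begin{equation}\label{eq:E}
E_{ij}=x\Big(1+q^{\lambda_i}\Big(E_{ij}
+\sum_{k\le\lambda'_j}\rho_kE_{i\vee k,j}\Big)\Big).
\end{equation}

\begin{lem}\label{lem:boxes}
We have $\beta_\lambda=\sum_{(i,j)\in\lambda}\rho_i\sigma_jE_{ij}$.
\end{lem}

\begin{proof}
Put $u=1/x$, $v_i=q^{\lambda_i}$ and $U_i=1+\sum_{k>i}\rho_kE_k$. Sum
\eqref{eq:E} against $\sigma_j$, using \eqref{eq:swap} and
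$1+\sum_{k\le i}\rho_k=t^i$. This gives $(u-v_it^i)E_i=v_iU_i-1$. With
$W_i=uU_i-t^i$, it follows that $(u-v_it^i)(uE_i+1)=v_iW_i$. Hence
\[
W_{i-1}=W_i+\rho_i(uE_i+1)=W_i\,\frac{u-v_it^{i-1}}{u-v_it^i}.
\]
Since $W_\ell=u-t^\ell$, we get $uU_0-1=W_0=\Omega_\lambda(u)$. Now compare
with \eqref{eq:beta}.
\end{proof}

\subsection{From the fixed-point equation to connected graphs}

Iterating Theorem~\ref{thm:fixed} directly would produce signs, from $1/(1+y)$,
and disconnected graphs, from the factor $Q$. The change of unknowns below
removes both.

\begin{prop}\label{prop:key}
Let $\cW$ be either $\cV$ or the identity. Let $Q\in\cP$ be the solution of
\begin{equation}\label{eq:fixedW}
Q=1+\beta_\lambda\Big(\frac{yQ}{1+y}\,\cW\Big)\cdot1 .
\end{equation}
Then $1-1/Q$ is obtained from $\bm\Gamma$ by replacing each graph $G$ with
$N^{q,t}_G(\lambda)$. Here $\bm\Gamma$ is defined by \eqref{eq:system} with the
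bracket $\{f,g\}=\cW(fg)-g\cW(f)$.
\end{prop}

\begin{proof}
Equation \eqref{eq:fixedW} determines $Q$ degree by degree, and $Q$ has
constant term $1$. Set
\begin{gather*}
\Gamma_{ij}=Q^{-1}\Big(E_{ij}\Big(\frac{yQ}{1+y}\cW\Big)\cdot1\Big),\\
a_{ij}=q^{\lambda_i}Q\Big(\Gamma_{ij}
+\sum_{k\le\lambda'_j}\rho_k\Gamma_{i\vee k,j}\Big),\qquad
A_i=q^{\lambda_i}+a_i .
\end{gather*}
Lemma~\ref{lem:boxes} and \eqref{eq:fixedW} give
\begin{equation}\label{eq:sum}
1-1/Q=\sum_i\rho_i\Gamma_i .
\end{equation}
Equation \eqref{eq:E}, together with $\cW1=1$, gives the first identity below.
The second follows by summing against $\sigma_j$:
\begin{equation}\label{eq:Gamma}
(1+y)\Gamma_{ij}=y(1+\cW a_{ij}),\qquad (1+y)\Gamma_i=y(\cW A_i-1).
\end{equation}
The series $A_i$ is invertible. We define
\[
\eta_{ij}=a_{ij}/A_i,\qquad
\omega_{ij}=\Gamma_{ij}-\Gamma_i\,\eta_{ij},\qquad
\tau_{ij}=\eta_{ij}-\omega_{ij}.
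\]
These series and $\Gamma_i$ have no constant term. We check
\eqref{eq:s1}--\eqref{eq:s3}.

Summing the definitions against $\sigma_j$ gives
$\eta_i=1-q^{\lambda_i}/A_i$ and $\omega_i=\Gamma_i(1-\eta_i)$. This is
\eqref{eq:s3}.

In \eqref{eq:Gamma}, subtract $\eta_{ij}$ times the second identity from the
first. We get
\[
(1+y)\,\omega_{ij}=y\big(1+\eta_{ij}+\cW(A_i\eta_{ij})-\eta_{ij}\cW A_i\big),
\]
which is \eqref{eq:s1}.

By \eqref{eq:swap} and \eqref{eq:sum},
\[
A_i=q^{\lambda_i}Q\Big(1+\Gamma_i+\sum_k\rho_k(\Gamma_{i\vee k}-\Gamma_k)\Big).
\]
Divide the identity $a_{ij}=A_i\eta_{ij}$ by $q^{\lambda_i}Q$, and substitute
$\Gamma_{kj}=\omega_{kj}+\Gamma_k\eta_{kj}$ for every box. This yields
\[
\omega_{ij}+\sum_{k\le\lambda'_j}\rho_k
\big(\omega_{i\vee k,j}+\Gamma_{i\vee k}\,\eta_{i\vee k,j}\big)
=\eta_{ij}+\sum_k\rho_k(\Gamma_{i\vee k}-\Gamma_k)\,\eta_{ij}.
\]
Only indices $k<i$ contribute to the last sum. For these, $k\le\lambda'_j$ and
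$\eta_{ij}=\eta_{i\vee k,j}$. That sum therefore equals
$\sum_{k\le\lambda'_j}\rho_k(\Gamma_{i\vee k}-\Gamma_k)\eta_{i\vee k,j}$, and
\eqref{eq:s2} follows.

The proof of Lemma~\ref{lem:eval} is valid for either bracket, so the
proposition follows from \eqref{eq:sum}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $Q=\Psi F_\lambda/F_\lambda$ we have
$1-1/Q=\sum C_{n,\nu}(\lambda)y^nh_\nu$ by definition. Apply
Theorem~\ref{thm:fixed}, Proposition~\ref{prop:key} with $\cW=\cV$, and
Proposition~\ref{prop:positive}.
\end{proof}

\section{Positivity and the Jack limit}\label{sec:conseq}

\subsection{Proof of Theorem~\ref{thm:stanley}}

The definitions give $F_\lambda[-\oM X]=\sum_\mu\Ch_\mu(\lambda)m_\mu$. Put
$X_k=x_1+\dots+x_k$. In the identity $F_\lambda[X-\oM y]=QF_\lambda[X]$,
substitute $y=x_k$ and $X=-\oM X_{k-1}$. Since $F_\lambda[0]=1$, we obtain
\begin{equation}\label{eq:product}
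\sum_\mu\Ch_\mu\,m_\mu[X_l]
=\prod_{k=1}^l\Big(1-\sum_{n,\nu,G}c^G_{n,\nu}\,N^{q,t}_G\,
x_k^n\,h_\nu[-\oM X_{k-1}]\Big)^{-1}.
\end{equation}
By \eqref{eq:Exp}, the polynomials $h_\nu[-\oM X_{k-1}]$ have coefficients in
$\NN[\sa,\sfb]$. Moreover $N^{q,t}_G$ is multiplicative under disjoint union.
Taking $l=\ell(\mu)$ and extracting the coefficient of $x^\mu$ proves the first
claim.

Now let $\lambda=[s_1^{r_1}\cdots s_k^{r_k}]$, and let $G$ have no isolated
vertex. Group the embeddings according to the rectangle that receives each black
vertex. This gives
\begin{equation}\label{eq:multirect}
N^{q,t}_G(\lambda)=\sum_{\varphi\colon V_\bullet\to\{1,\dots,k\}}\
\prod_{v\in V_\bullet}\mathsf r_{\varphi(v)}
\prod_{w\in V_\circ}\mathsf s_{\max\{\varphi(v)\,:\,v\sim w\}},
\end{equation}
and the second claim follows.\qed

\subsection{Proof of Theorem~\ref{thm:kerov}}

The next lemma is due in substance to Dołęga, Féray and Śniady \cite{DFS10} and
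to Féray \cite{Fer15}. We include a short proof. Let $cc(G)$ be the number of
connected components of $G$.

\begin{lem}\label{lem:functional}
Let $\pi\ne\emptyset$. On the $\KK$-span of the functions $N^{q,t}_G$, for $G$
without isolated vertices, there is a linear form $I_\pi$ such that
$I_\pi(N^{q,t}_G)=(-1)^{cc(G)}\ex_\pi(G)$.
\end{lem}

\begin{proof}
Let $k=\ell(\pi)$. The points $(\mathsf r,\mathsf s)$ arising from partitions
are Zariski dense in $\KK^{2k}$. Indeed, they are the images of the points
$(t^{r_1},\dots,t^{r_k},q^{s_1-s_2},\dots,q^{s_k})$ under a dominant polynomial
map. So every coefficient of \eqref{eq:multirect} is a linear form on our span.

The coefficient of $\mathsf r_1\cdots\mathsf r_k$ vanishes unless
$|V_\bullet|=k$. In that case it records the sequences
$(|\partial\{v_1,\dots,v_i\}|)_{i\le k}$, over all orderings $v_1,\dots,v_k$ of
$V_\bullet$. Hence the sum over orderings of any fixed function of this
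sequence is a linear form.

Suppose that $|V_\bullet|=k$ and $|V_\circ|=|\pi|$; otherwise $\ex_\pi(G)=0$.
For $m$ with values $\pi$, let $f(T)=|\partial T|-\sum_{v\in T}m(v)$, and put
\[
\xi(G,m)=\sum(-1)^p,
\]
the sum being over chains
$\emptyset=T_0\subsetneq\dots\subsetneq T_p=V_\bullet$ with $f(T_i)\le0$ for
all $i$. Each chain consists of initial segments of exactly
$\prod_i|T_i\setminus T_{i-1}|!$ orderings. Therefore $\sum_m\xi(G,m)$,
extended by zero to the other graphs, is a linear form of the kind just
described. It remains to compute $\xi(G,m)$.

If $m$ is expanding, the sets with $f(T)\leq0$ form a Boolean lattice of rank
$cc(G)$. Hence $\xi(G,m)=(-1)^{cc(G)}$.

In general, realize the order complex of the proper non-empty subsets of
$V_\bullet$ as a sphere around the origin of
$\mathbb R^{V_\bullet}/\mathbb R\mathbf 1$, by $T\mapsto\mathbf 1_T$. The
function
\[
\hat f(x)=\sum_{w\in V_\circ}\max_{v\sim w}x_v-\sum_{v}m(v)x_v
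\]
is convex, is linear on the cone over each simplex, and satisfies
$\hat f(\mathbf 1_T)=f(T)$. Let $K$ be the convex cone $\{\hat f\le0\}$. Its
intersection with the sphere deformation retracts onto the subcomplex spanned
by the sets with $f(T)\le0$. The reduced Euler characteristic of this
subcomplex is $\xi(G,m)$. If $K$ is not a linear subspace, the intersection is
contractible and $\xi(G,m)=0$.

Suppose finally that $K$ is a subspace. We have $\hat f(x)+\hat f(-x)\ge0$,
with equality exactly when $x$ is constant on each component. So $K$ consists
exactly of these vectors, and $\hat f$ vanishes on it. This says that $m$ is
expanding.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kerov}]
Let $Q_0\in\KK[[y]]$ solve \eqref{eq:fixedW} with $\cW$ the identity, and put
$u=(1+y)/(yQ_0)$. Then $Q_0=1+\beta_\lambda(1/u)$, so \eqref{eq:beta} gives
$\Omega_\lambda(u)=uQ_0-1=y^{-1}$. Hence
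\[
1-1/Q_0=-\sum_{n\ge1}R_{n+1}y^n .
\]
By \eqref{eq:fixedW}, $-R_{n+1}$ is $[x^n]\beta_\lambda$ plus a universal
polynomial in the lower coefficients. So the coefficients of $\beta_\lambda$
are polynomials in the $R_i$. By Theorem~\ref{thm:fixed}, $-C_{n,\nu}$ is then
a polynomial in the $R_i$ over $\KK$. Its constant term is zero, as one sees at
$\lambda=\emptyset$.

By Proposition~\ref{prop:key}, $-R_{n+1}$ is the evaluation of
$[y^n]\bm\Gamma$ for the system \eqref{eq:system} with zero bracket. In that
system, by induction, all graphs are trees and the root of every marked graph
is a leaf. Every graph in $\bm\tau$ has at least two black vertices. So the
only tree with one black vertex in $[y^n]\bm\Gamma$ is the star $K_{1,n}$, with
coefficient $1$.

A tree with at least two black vertices has no expanding function. Indeed, it
has a white vertex of some degree $d\ge2$. Removing this vertex splits
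$V_\bullet$ into $T_1,\dots,T_d$, and $\sum_if(T_i)=d-1$, so the $f(T_i)$
cannot all be positive. A disjoint union of stars $K_{1,n_i}$ has exactly one
expanding function, with values $n_i$. Lemma~\ref{lem:functional} therefore
gives
\[
I_\pi\Big(\prod_iR_{\mu_i+1}\Big)=\delta_{\pi,\mu}.
\]
Thus the coefficient of $\prod_iR_{\pi_i+1}$ in $-C_{n,\nu}$ is
$I_\pi(-C_{n,\nu})$. The graphs in Theorem~\ref{thm:main} are connected, so
this equals $\sum_Gc^G_{n,\nu}\ex_\pi(G)$.
\end{proof}

\begin{rmq}
Disconnected graphs cannot be avoided in Theorem~\ref{thm:stanley}, even for
partitions with one part. We have
$\Ch_{(2)}=C_{2,\emptyset}+C_{1,\emptyset}^2$, so $I_{(1,1)}(\Ch_{(2)})=1$ by
\eqref{eq:example}. On a positive combination of connected graphs, $I_{(1,1)}$
takes a value in $-\NN[\sa,\sfb]$.
\end{rmq}

\subsection{Proof of Corollary~\ref{cor:jack}}\label{ssec:jack}

By (M1), both sides of Theorem~\ref{thm:main} are Laurent polynomials in $q,t$.
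We may therefore set $t=e^\epsilon$ and $q=e^{-\alpha\epsilon}$ with
$\alpha>0$. Replace $p_k$ by $k\epsilon^{1-k}p_k$ and $y$ by $y/\epsilon$, and
let $\epsilon\to0$. By (M4), $F_\lambda\to F^{(\alpha)}_\lambda$. In the new
variables, $X\mapsto X-\oM y$ adds $\alpha k\epsilon y^k(1+O(\epsilon))$ to
$p_k$. Hence
\[
\frac1\epsilon\Big(1-\frac{F_\lambda}{\Psi F_\lambda}\Big)\longrightarrow
\sum_{n\ge1}\alpha n\,y^n\frac{\partial}{\partial p_n}\log F^{(\alpha)}_\lambda .
\]
On the other side, $h_k$ becomes $\epsilon^{1-k}(p_k+O(\epsilon))$, and
\[
\sa=\epsilon^2(\alpha+O(\epsilon)),\quad
\sfb=\epsilon(b+O(\epsilon)),\quad
N^{q,t}_G=\epsilon^{|V|}\big((-\alpha)^{|V_\circ|}N_G+O(\epsilon)\big).
\]
So the term $\sa^g\sfb^dy^nh_\nu N^{q,t}_G$ carries the factor
$\epsilon^{1+\delta}$, where $\delta\ge0$ is the difference between the two
sides of \eqref{eq:euler}. Only the terms with $\delta=0$ contribute to the
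limit, which proves the formula.

The same rescaling gives \eqref{eq:Chlimit}. Indeed,
$\epsilon^{-|\mu|}\Ch_\mu$ is the coefficient of $m_\mu(x)$ in the rescaled
$F_\lambda$ at $p_k=\alpha k\epsilon(1+O(\epsilon))p_k(x)$. The function
$m_\mu$ occurs in $p_\mu$ with coefficient $\prod_im_i(\mu)!$, and otherwise
only in $p_\nu$ with $\ell(\nu)>\ell(\mu)$.

Finally let $\mathcal A=\NN[b,r_1,\dots,r_k,-s_1,\dots,-s_k]$. By the
unweighted version of \eqref{eq:multirect},
$(-1)^{|V_\circ|}N_G\in\mathcal A$. Every graph in the corollary has a white
vertex, so we can divide by $\alpha=1+b$. This shows that
$n\,\partial_{p_n}\log F^{(\alpha)}_\lambda\in\mathcal A[[p_1,p_2,\dots]]$. The
set $F^{(\alpha)}_\lambda\cdot\mathcal A[[p_1,p_2,\dots]]$ is thus stable under
the operators $n\,\partial_{p_n}$. It follows that
\[
(-1)^{|\mu|}z_\mu\theta^{(\alpha)}_\mu(\lambda)
=\prod_i\big(\mu_i\,\partial_{p_{\mu_i}}\big)F^{(\alpha)}_\lambda\Big|_{p=0}
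\in\mathcal A,
\]
which is Theorem~\ref{thm:BD}.\qed

\end{document}
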